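\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Liouville rigidity for convex Lagrangians]
{Liouville Rigidity under the Pohozaev Condition for Convex Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove a Gidas--Spruck theorem for nonnegative weak solutions of
\[
\diver\bigl(DA(\nabla u)\bigr)+f(u)=0\qquad\text{in }\R^n,
\]
where $A$ is convex, superlinear, and even in each variable. The subcritical
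Pohozaev condition, which classically excludes solutions of finite energy,
excludes every nontrivial bounded solution, and every nontrivial solution if
$f$ is superlinear relative to $A$. The Lagrangian need not be rotationally
invariant, homogeneous, strictly convex, or finite. For the orthotropic equation
$\sum_i\partial_i(|\partial_iu|^{p_i-2}\partial_iu)+u^{q-1}=0$ we show that a
nontrivial bounded nonnegative entire solution exists if and only if
$\sum_i(1/p_i-1/q)_+\geqslant1$, and we obtain universal interior bounds. For
nondegenerate Lagrangians we also treat the critical exponent. The Lorentzian
mean curvature equation is a special case. The proof uses no Bochner-type
identity. It rests on a new energy inequality for supersolutions, obtained by
inflating level sets along lines.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

This paper concerns nonnegative solutions of
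\begin{equation}\label{eq:main}
\diver\bigl(DA(\nabla u)\bigr)+f(u)=0\qquad\text{in }\R^n,\quad n\geqslant2,
\end{equation}
the Euler--Lagrange equation of
\[
J(v)\coloneqq\int_{\R^n}\bigl(A(\nabla v)-F(v)\bigr)\,\mathrm dx,
\qquad F(t)\coloneqq\int_0^tf(s)\,\mathrm ds.
\]
There are two kinds of nonexistence theorems for \eqref{eq:main}. The identity
of Pohozaev \cite{Pohozaev} and Pucci and Serrin \cite{PucciSerrin} applies to
any Lagrangian and identifies the critical exponent, but it requires finite
energy. The theorem of Gidas and Spruck \cite{GidasSpruck} for
$\Delta u+u^{q-1}=0$, $2<q<2^*\coloneqq\frac{2n}{n-2}$, assumes nothing at
infinity, as is needed in blow-up analysis, but its proof is specific to the
operator. It is natural to ask whether the Pohozaev condition alone implies
the unconditional theorem.

So far this has been established one operator at a time. Serrin and Zou
\cite{SerrinZou} treated the $p$-Laplacian, Liang, Wu, and Yan \cite{LWY} its
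Finsler version, and Zhou and Zhu \cite{ZhouZhu} the sum of two
$p$-Laplacians. For the Lorentzian mean curvature equation
\begin{equation}\label{eq:lorentz}
\diver\Bigl(\frac{\nabla u}{\sqrt{1-|\nabla u|^2}}\Bigr)+u^{q-1}=0,
\end{equation}
Byeon, Ikoma, Malchiodi, and Mari \cite{BIMM} excluded solutions of finite
energy for $2<q\leqslant2^*$ and conjectured that the energy assumption is
superfluous. Ma, Wu, Wu, and Yu \cite{MWWY} proved this for classical
solutions; their paper is our starting point. The classification of critical
solutions by Caffarelli, Gidas, and Spruck \cite{CGS} has been extended to the
$p$-Laplacian and its Finsler version by Zhang \cite{Zhang} and Le \cite{Le}.
All these quasilinear Liouville theorems use a differential identity of
Bochner--Obata type, and in all of them $A$ is a function of a single norm.
The recent proof of the Lane--Emden conjecture \cite{OpenAI} localizes the
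Pohozaev identity instead, by means of the kernel of a linear operator.

Neither method is available for the orthotropic equation
\begin{equation}\label{eq:ortho}
\Delta_{\vec p}\,u+u^{q-1}=0,\qquad
\Delta_{\vec p}\,u\coloneqq\sum_{i=1}^n
\partial_i\bigl(|\partial_iu|^{p_i-2}\partial_iu\bigr).
\end{equation}
Its Dirichlet problem was studied in \cite{FGK}, its critical solutions of
finite energy in \cite{ElHamidiRakotoson,Vetois}, and the associated inequality
in \cite{DAmbrosio}. To our knowledge, the Liouville theorem up to the Sobolev
exponent has been open for \eqref{eq:ortho}.

We answer the question for all convex Lagrangians with coordinate symmetry.
Call $A:\R^n\to[0,\infty]$ \emph{admissible} if
\begin{itemize}
\item $A$ is convex, lower semicontinuous, and even in each variable;
\item $A(0)=0$, and $A(\xi)/|\xi|\to\infty$ as $|\xi|\to\infty$;
\item the interior $\mathcal O$ of $\{A<\infty\}$ contains $0$, and
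$A\in C^1(\mathcal O)$.
\end{itemize}
We write $A_i\coloneqq\partial A/\partial\xi_i$ and always assume
$f\in C([0,\infty))$. A \emph{solution} is a nonnegative function
$u\in W^{1,1}_{\mathrm{loc}}$ such that $\nabla u\in\mathcal O$ a.e., the
functions $\nabla u\cdot DA(\nabla u)$, $f(u)$, $F(u)$ are locally integrable,
and \eqref{eq:main} holds in distributions. For a \emph{supersolution} we
require only $-\diver DA(\nabla u)\geqslant f(u)$.

\begin{theorem}\label{thm:main}
Let $A$ be admissible and let $f>0$ on $(0,\infty)$. Suppose that, for some
$p_1,\dots,p_n,q\geqslant1$,
\begin{equation}\label{eq:pohozaev-condition}
A(\xi)\leqslant\sum_{i=1}^n\frac{\xi_iA_i(\xi)}{p_i}\quad(\xi\in\mathcal O),
\qquad tf(t)\leqslant qF(t)\quad(t>0),
\end{equation}
and
\begin{equation}\label{eq:subcritical}
\sum_{i=1}^n\Bigl(\frac1{p_i}-\frac1q\Bigr)_+<1.
\end{equation}
Then every bounded entire solution of \eqref{eq:main} is zero. Every entire
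solution is zero if, in addition, one of the following holds:
\begin{enumerate}
\item[(i)] there are $\gamma>1$ and $C>0$ with $A(t^\gamma e_i)\leqslant CF(t)$
for all $t\geqslant1$ and all $i$;
\item[(ii)] $\mathcal O$ is bounded and $tf(t)\to\infty$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

Conditions \eqref{eq:pohozaev-condition} and \eqref{eq:subcritical} give a sign
to the Pohozaev identity with multiplier $\sum_i\alpha_ix_i\partial_iu+u/q$,
for suitable $\alpha_i>0$. If all $p_i$ equal $p<n$, then
\eqref{eq:subcritical} reads $q<np/(n-p)$. For nondegenerate Lagrangians we also
reach the endpoint.

\begin{theorem}[The critical exponent]\label{thm:critical}
Let $n\geqslant3$, and let $A$ be admissible with $A\in C^2(\mathcal O)$ and
$D^2A>0$. Let $f>0$ on $(0,\infty)$, and let $f(t)/t^{2^*-1}$ have a finite
positive limit as $t\downarrow0$. Suppose that
\[
2A(\xi)\leqslant\xi\cdot DA(\xi)\quad(\xi\in\mathcal O\setminus\{0\}),
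\qquad tf(t)\leqslant2^*F(t)\quad(t>0),
\]
and that one of these two inequalities is everywhere strict. If $u\in C^1(\R^n)$
is a bounded solution of \eqref{eq:main} whose gradient stays in a compact
subset of $\mathcal O$, then $u\equiv0$.
\end{theorem}

For \eqref{eq:lorentz} one takes $A(\xi)=1-\sqrt{1-|\xi|^2}$ on the closed unit
ball and $A=\infty$ outside. With $W=(1-|\xi|^2)^{-1/2}$ we have
$\xi\cdot DA-2A=(W-1)^2/W$. Thus Theorem~\ref{thm:main}(ii) applies to weak
solutions for all $1<q<2^*$, without any gradient estimate.
Theorem~\ref{thm:critical}, combined with the a priori bounds of
\cite[Theorem~1.2]{MWWY}, recovers the endpoint case of
\cite[Theorem~1.1]{MWWY}. Theorem~\ref{thm:main} also contains the subcritical
theorems for power nonlinearities in \cite{GidasSpruck,SerrinZou,ZhouZhu}.
Since the condition on $A$ is preserved under sums, it covers arbitrary
combinations of isotropic, orthotropic, and relativistic terms.

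For \eqref{eq:ortho} we obtain the exact range of exponents. In particular,
\eqref{eq:subcritical} is optimal for every choice of $p_1,\dots,p_n>1$.

\begin{corollary}[The orthotropic Lane--Emden equation]\label{cor:ortho}
Let $p_1,\dots,p_n,q>1$.
\begin{enumerate}
\item[(a)] Equation \eqref{eq:ortho} has a nontrivial bounded entire solution
if and only if $\sum_i(1/p_i-1/q)_+\geqslant1$.
\item[(b)] If $q>\max_ip_i$ and \eqref{eq:subcritical} holds, then every entire
solution is zero. Moreover, there is $C=C(n,\vec p,q)$ such that every solution
in an open set $\Omega\subsetneq\R^n$ satisfies
\[
u(x)\leqslant\frac C{d(x)}\quad\text{a.e.},\qquad
d(x)\coloneqq\inf_{y\notin\Omega}\max_i|x_i-y_i|^{p_i/(q-p_i)}.
\]
\end{enumerate}
\end{corollary}

The novelty of these results is the generality of the operator. For the
Laplacian, weaker conditions on $f$ are known to suffice
\cite{QuittnerSouplet,JleliSamet}. We do not know whether the symmetry of $A$
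can be dropped; in particular, we do not recover \cite{LWY} for general norms.

Both theorems come from the following inequality, which involves no exponent
and no sign condition on $f$.

\begin{theorem}[Directional energy inequality]\label{thm:energy}
Let $A$ be admissible, and let $u$ be an entire supersolution of
\eqref{eq:main} with $\essinf u=0$. If $v\in W^{1,1}(\R^n)\cap L^\infty(\R^n)$
and $0\leqslant v\leqslant u$, then
\begin{equation}\label{eq:energy}
\int_{\{v=u\}}A_i(\nabla u)\,\partial_iu\,\mathrm dx\leqslant J(v),
\qquad i=1,\dots,n.
\end{equation}
\end{theorem}

For a rapidly decaying solution and $v=u$, equality holds: this is the Pohozaev
identity for dilations of $x_i$. Localizing that identity to $B_R$ in the usual
way produces boundary terms multiplied by $R$, which are as large as the energy
in $B_R$. In \eqref{eq:energy} there is no factor $x$. One pays only the energy
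of the layer in which $v$ passes from $u$ to $0$, however thin it is compared
with $R$. The inequality may be seen as an integral counterpart, for
supersolutions, of Modica's estimate \cite{Modica}.

Here is the idea of its proof. We minimize a penalization of $J$ between the
obstacles $v$ and $u$. A variational form of the sliding method \cite{BN} shows
that $J\geqslant0$ below $u$, so a minimizer $w$ exists. Dilations of $w$ violate
the lower obstacle. Instead we \emph{inflate} $w$: on each line parallel to
$e_i$, we expand the superlevel sets in place by a factor $\Lambda>1$. The
result lies above $w$ and has no more energy than the dilation. Cutting it
back below $u$ costs $o(\Lambda-1)$, because $u$ is a supersolution.
Differentiation at $\Lambda=1$ gives \eqref{eq:energy}.

The inflation is modeled on a dilation composed with Brock's continuous Steiner
symmetrization \cite{Brock}, which Yang \cite{Yang} has recently applied to
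singular solutions of the critical $p$-Laplace equation. We construct it
directly from Riesz's rising sun lemma \cite{Riesz}. Its energy is estimated
by the principle that rearrangements compatible with Minkowski sums satisfy a
P\'olya--Szeg\H o inequality; see \cite{BGGK}. Theorem~\ref{thm:main} then
follows by Widman's hole filling \cite{Widman}, with no regularity theory. For
Theorem~\ref{thm:critical} we add a Harnack inequality of Schoen's type, proved
along the lines of the neck arguments in \cite{Zhang,MWWY}. From \cite{MWWY} we
also take the idea of counting cores by means of a defect.

Section~\ref{sec:prelim} contains the cutting and sliding lemmas,
Section~\ref{sec:inflation} constructs the inflation, and
Section~\ref{sec:energy} proves Theorem~\ref{thm:energy}.
Theorems~\ref{thm:main} and~\ref{thm:critical} are proved in
Sections~\ref{sec:liouville} and~\ref{sec:critical}, and
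Corollary~\ref{cor:ortho} in Section~\ref{sec:ortho}.

\section{Variational preliminaries and sliding}\label{sec:prelim}

Let $A$ be admissible. It is nondecreasing in each $|\xi_i|$, so
$\xi_iA_i(\xi)\geqslant0$, and $A(\xi)\leqslant C|\xi|$ near $0$. For an entire
supersolution $u$, set
\[
X\coloneqq DA(\nabla u),\qquad H\coloneqq X\cdot\nabla u.
\]
Convexity and evenness give, for all $\xi\in\R^n$,
\begin{equation}\label{eq:convexity}
X\cdot(\xi-\nabla u)\leqslant A(\xi)-A(\nabla u),\qquad
A(\nabla u)\leqslant H,\qquad |X\cdot\xi|\leqslant H+A(\xi).
\end{equation}
In particular $X\in L^1_{\mathrm{loc}}$. Any bounded, compactly supported
$\varphi\in W^{1,1}$ with $\varphi\geqslant0$ and $A(\nabla\varphi/2)\in L^1$
is a legitimate test function. Indeed, for a mollifier $\varrho$, Jensen's
inequality gives
$|X\cdot\nabla(\varrho*\varphi)|\leqslant2H+2\varrho*A(\nabla\varphi/2)$, and
Vitali's theorem applies.

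Write $\mathcal A(v)\coloneqq\int A(\nabla v)$ and
\[
\mathcal V\coloneqq\bigl\{v\in L^1\cap L^\infty\cap W^{1,1}_{\mathrm{loc}}(\R^n):
v\geqslant0,\ \mathcal A(v)<\infty\bigr\}.
\]
Minima and maxima of functions are denoted by $\wedge$ and $\vee$. We use two
properties of $\mathcal V$.

\emph{Lower semicontinuity.} If $v_k\in\mathcal V$ are uniformly bounded,
$v_k\to v$ in $L^1$, and $\mathcal A(v_k)$ is bounded, then $v\in\mathcal V$ and
$\mathcal A(v)\leqslant\liminf\mathcal A(v_k)$. This holds because $A$ is
convex, lower semicontinuous, and superlinear.

\emph{Approximation.} For $v\in\mathcal V$ there are $v_k\in C_c^\infty$ with
$0\leqslant v_k\leqslant\|v\|_\infty$, $v_k\to v$ in $L^1$, and
$\mathcal A(v_k)\to\mathcal A(v)$. To see this, let $0<\theta<1$ and let
$\zeta_R$ be a standard cutoff at radius $R$. For large $R$, convexity gives
\[
A\bigl(\nabla(\theta\zeta_Rv)\bigr)\leqslant\theta A(\zeta_R\nabla v)
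+(1-\theta)A\Bigl(\frac{\theta v\nabla\zeta_R}{1-\theta}\Bigr)
\leqslant A(\nabla v)+\frac{Cv}R.
\]
Now mollify, which does not increase $\mathcal A$, and take a diagonal sequence.

Given $M>0$, let $\omega$ denote the modulus of continuity of $f$ on $[0,M]$.
It is a bounded nondecreasing function on $[0,\infty)$ with $\omega(0+)=0$.

\begin{lemma}[Cutting]\label{lem:cutting}
Let $u$ be an entire supersolution, let $v\in\mathcal V$ with $v\leqslant M$,
and set $z\coloneqq(v-u)_+$. Then $v\wedge u\in\mathcal V$, and
\begin{align}
\int f(u)z&\leqslant\mathcal A(v)-\mathcal A(v\wedge u)
\leqslant\int_{\{u<v\}}A(\nabla v),\label{eq:cut1}\\
J(v\wedge u)&\leqslant J(v)+\int z\,\omega(z).\label{eq:cut2}
\end{align}
\end{lemma}

\begin{proof}
If $v$ has compact support, then $z$ is a test function, and
\eqref{eq:convexity} gives
\[
\int f(u)z\leqslant\int_{\{u<v\}}X\cdot(\nabla v-\nabla u)
\leqslant\int_{\{u<v\}}\bigl(A(\nabla v)-A(\nabla u)\bigr).
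\]
This is the first inequality in \eqref{eq:cut1}. It extends to all
$v\in\mathcal V$ by approximation and lower semicontinuity, since only the set
$\{u<M\}$ contributes to the left side. The second inequality is clear.
Finally, \eqref{eq:cut2} follows from
$F(u+z)-F(u)-f(u)z\leqslant z\,\omega(z)$.
\end{proof}

\begin{lemma}[Sliding]\label{lem:sliding}
Let $u$ be an entire supersolution with $\essinf u=0$. Then $J(v)\geqslant0$ for
every $v\in\mathcal V$ with $v\leqslant u$.
\end{lemma}

\begin{proof}
Take $M\geqslant\|v\|_\infty$ and a dense sequence $h_0=0,h_1,h_2,\dots$ in
$\R^n$. Fix $m$, and divide each side of the polygonal path $h_0h_1\cdots h_m$
into $N$ equal parts. Let $y_0=0,y_1,\dots,y_{mN}$ be the successive division
points, and set
\[
\delta_N(x)\coloneqq\max_k|u(x+y_k)-u(x+y_{k-1})|.
\]
For a.e.\ $x$, the function $|\nabla u(x+\cdot)|$ is integrable along the path,
and each difference is bounded by its integral over $[y_{k-1},y_k]$. Hence
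$\delta_N\to0$ a.e.

Define $v_0\coloneqq v$, $v_k\coloneqq v_{k-1}\wedge u(\cdot+y_k)$, and
$z_k\coloneqq v_{k-1}-v_k$. Since $v_{k-1}\leqslant u(\cdot+y_{k-1})$, we have
$z_k\leqslant\delta_N$. Also $\sum_kz_k\leqslant v$. Translates of $u$ are
supersolutions, so summing \eqref{eq:cut2} gives
\[
J(v)+\int v\,\omega(\delta_N)\geqslant J(v_{mN})\geqslant-C\int v_{mN}
\geqslant-C\int v\wedge\min_{j\leqslant m}u(\cdot+h_j),
\]
where $C=\max_{[0,M]}|f|$. The integral on the left tends to zero as
$N\to\infty$. For each $\varepsilon>0$ the set $\{u<\varepsilon\}$ has positive
measure, so its translates by the vectors $-h_j$ cover almost all of $\R^n$.
Thus $\inf_ju(\cdot+h_j)=0$ a.e., and the right side tends to zero as
$m\to\infty$.
\end{proof}

\section{An inflation of level sets}\label{sec:inflation}

For $\lambda>1$ and a set $E\subset\R$ of finite measure, define the open sets
\[
R^+_\lambda E\coloneqq\bigl\{x:\lambda|E\cap(y,x)|>x-y\text{ for some }y<x\bigr\},
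\qquad R^-_\lambda E\coloneqq-R^+_\lambda(-E).
\]
Given $\Lambda>1$, put
\[
\lambda\coloneqq\frac{\Lambda+1}2,\qquad\mu\coloneqq\frac\Lambda\lambda,\qquad
T\coloneqq R^-_\mu R^+_\lambda.
\]
These operations preserve inclusions, ignore null sets, and commute with
translations and with increasing unions.

\begin{lemma}\label{lem:sets}
The map $T$ has the following properties.
\begin{enumerate}
\item[(a)] $E\subset TE$ up to a null set, and $|TE|=\Lambda|E|$.
\item[(b)] $TE+[-\Lambda r,\Lambda r]\subset T(E+[-r,r])$ for bounded $E$ and
$r\geqslant0$.
\item[(c)] $\dist(x,E)\leqslant(\Lambda-1)|E|$ for every $x\in TE$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The set $R^+_\lambda E$ contains the density points of $E$. It consists of
the points where $g(x)\coloneqq\lambda|E\cap(-\infty,x)|-x$ exceeds its running
minimum. Since $g(x)\to\mp\infty$ as $x\to\pm\infty$, each component is a bounded
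interval $I$ at whose endpoints $g$ takes equal values. Thus
$|I|=\lambda|E\cap I|$, and summation gives $|R^+_\lambda E|=\lambda|E|$. The
same argument applies to $R^-_\mu$.

(b) Let $x\in R^+_\lambda E$, with $y$ as in the definition, and let
$0\leqslant s\leqslant\lambda r$. The set $(E\cap(y,x))+[0,s/\lambda]$ lies in
$(E+[0,r])\cap(y,x+s)$. Its measure is at least
$|E\cap(y,x)|+s/\lambda>(x+s-y)/\lambda$. Therefore
\[
R^+_\lambda E+[0,\lambda r]\subset R^+_\lambda(E+[0,r]).
\]
Combining this with its mirror image for $R^-_\mu$, we get
\[
TE+[\lambda r-\Lambda r,\lambda r]\subset T(E+[0,r]).
\]
By the choice of $\lambda$, both intervals have midpoint $r/2$. Translation
gives (b).

(c) With $x,y$ as above, $E$ meets $(y,x)$ and
$|(y,x)\setminus E|<(\lambda-1)|E|$. Hence
$\dist(x,E)\leqslant(\lambda-1)|E|$. The second operation adds at most
$(\mu-1)\lambda|E|$.
\end{proof}

Write $x=(x_1,x')$. For nonnegative $v\in L^1\cap L^\infty(\R^n)$, define
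$Tv\geqslant0$ on every line on which $v(\cdot,x')$ is integrable by
\[
\{Tv(\cdot,x')>t\}=T\{v(\cdot,x')>t\},\qquad t>0.
\]
The function $Tv$ is measurable, since $y$ may be taken rational in the
definition of $R^\pm_\lambda$. By Lemma~\ref{lem:sets}(a),
\begin{equation}\label{eq:equimeasurable}
v\leqslant Tv\leqslant\|v\|_\infty\ \text{ a.e.},\qquad
\int_\R G(Tv)\,\mathrm dx_1=\Lambda\int_\R G(v)\,\mathrm dx_1
\end{equation}
for a.e.\ $x'$ and every $G\in C^1$ with $G(0)=0$. Since
$|Tv-Tw|\leqslant T(v\vee w)-T(v\wedge w)$, it follows that
$\|Tv-Tw\|_1\leqslant\Lambda\|v-w\|_1$.

\begin{proposition}\label{prop:inflation}
If $v\in\mathcal V$, then $Tv\in\mathcal V$ and
\begin{equation}\label{eq:polya}
\mathcal A(Tv)\leqslant\Lambda\int A(\Lambda^{-1}\partial_1v,\nabla'v)\,\mathrm dx.
\end{equation}
Moreover, $\|(Tv-v)(\cdot,x')\|_{L^\infty(\R)}\to0$ as $\Lambda\downarrow1$, for
a.e.\ $x'$.
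\end{proposition}

\begin{proof}
Set $Sv(x)\coloneqq Tv(\Lambda x_1,x')$ and
$B(\xi)\coloneqq A(\xi_1/\Lambda,\xi')$. Then $S$ preserves integrals, $B$ is
admissible, $B\leqslant A$, and \eqref{eq:polya} is equivalent to
\begin{equation}\label{eq:polya-S}
\int B(\nabla Sv)\leqslant\int B(\nabla v).
\end{equation}
By approximation and lower semicontinuity for $B$, and the continuity of $S$ in
$L^1$, we may assume $v\in C_c^\infty$. The functions
$\min_\zeta\{B(\zeta)+k|\xi-\zeta|^2\}$ are convex, even in each variable, and
increase to $B$. By monotone convergence we may therefore assume that $B$ is
finite.

Let $w\geqslant0$ be continuous with compact support, let $y\in\R^n$, and let
$c\geqslant0$. Suppose that
\[
v(x_1+s,x'+y')\leqslant w(x)+c\qquad\text{for all }x\text{ and all }|s|\leqslant|y_1|.
\]
We claim that
\begin{equation}\label{eq:transfer}
Sv(x+y)\leqslant Sw(x)+c\qquad\text{for all }x.
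\end{equation}
Indeed, for $t>0$ the set $E\coloneqq\{v(\cdot,x'+y')>t+c\}$ satisfies
$E+[-|y_1|,|y_1|]\subset\{w(\cdot,x')>t\}$. If $Sv(x+y)>t+c$, then
$\Lambda(x_1+y_1)\in TE$, and Lemma~\ref{lem:sets}(b) gives $Sw(x)>t$.

Taking $w=v$ and $c=\|\nabla v\|_\infty|y|$ shows that $Sv$ is Lipschitz. Next
let $B^*$ be the Legendre transform of $B$. It is nonnegative, superlinear,
nondecreasing in $|y_1|$, and $B^*(0)=0$. For $0<r<1$ set
\[
w_r(x)\coloneqq\sup_y\{v(x+ry)-rB^*(y)\}\geqslant v(x).
\]
Only a fixed bounded set of $y$ matters in this supremum. Hence the $w_r$ are
continuous, have a common compact support, and
$(w_r-v)/r\to B(\nabla v)$ uniformly as $r\downarrow0$. Apply
\eqref{eq:transfer} with $w=w_r$, the vector $ry$, and $c=rB^*(y)$, whenever
this is finite. We obtain
\[
\frac{Sw_r(x)-Sv(x)}r\geqslant\frac{Sv(x+ry)-Sv(x)}r-B^*(y).
\]
The left side is therefore nonnegative, and its lower limit is at least
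$B(\nabla Sv(x))$ wherever $Sv$ is differentiable. Its integral equals
$\int(w_r-v)/r$. Fatou's lemma proves \eqref{eq:polya-S}.

For the last assertion let $v\in\mathcal V$. On almost every line, $v$ and
$A(\partial_1v\,e_1)$ are integrable. Since
$|s|\leqslant C_\varepsilon+\varepsilon A(se_1)$ for each $\varepsilon>0$, the
function $v$ is uniformly continuous on such a line. If
$Tv(x)>t\geqslant\varepsilon$, then by Lemma~\ref{lem:sets}(c) the point $x_1$
is within $(\Lambda-1)\|v(\cdot,x')\|_1/\varepsilon$ of $\{v(\cdot,x')>t\}$.
Thus $Tv\leqslant v+\varepsilon$ on the line when $\Lambda$ is close to $1$.
\end{proof}

\section{The directional energy inequality}\label{sec:energy}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
We may assume that $i=1$ and $v\in\mathcal V$. Fix $M>\|v\|_\infty$ and
$\sigma>0$, and define
\[
J_\sigma(w)\coloneqq J(w)+\sigma\int w,\qquad
\mathcal K\coloneqq\{w\in\mathcal V:v\leqslant w\leqslant u\wedge M\},\qquad
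m\coloneqq\inf_{\mathcal K}J_\sigma.
\]
By Lemma~\ref{lem:sliding}, $J_\sigma(w)\geqslant\sigma\int w$ on $\mathcal K$.
In particular $0\leqslant m\leqslant J_\sigma(v)$.

\smallskip\noindent
\emph{Existence of a minimizer.}
The class $\mathcal K$ is closed under $\wedge$ and $\vee$, and
$J_\sigma(w\wedge\tilde w)+J_\sigma(w\vee\tilde w)=J_\sigma(w)+J_\sigma(\tilde w)$.
Hence
\[
J_\sigma(w\wedge\tilde w)-m\leqslant(J_\sigma(w)-m)+(J_\sigma(\tilde w)-m).
\]
Choose $w_j\in\mathcal K$ with $J_\sigma(w_j)\leqslant m+2^{-j}$. By dominated
convergence and lower semicontinuity,
$\underline w_k\coloneqq\inf_{j\geqslant k}w_j$ belongs to $\mathcal K$ and
$J_\sigma(\underline w_k)\leqslant m+2^{1-k}$. The functions $\underline w_k$
increase and are bounded in $L^1$. They therefore converge in $L^1$ to some
$w\in\mathcal K$ with $J_\sigma(w)=m$.

\smallskip\noindent
\emph{The first variation.}
Since $w\leqslant Tw\leqslant M$, the function $Tw\wedge u$ belongs to
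$\mathcal K$. Since $w\leqslant u$, we have $(Tw-u)_+\leqslant Tw-w$.
Lemma~\ref{lem:cutting} gives
\[
m\leqslant J_\sigma(Tw\wedge u)\leqslant J_\sigma(Tw)+\int(Tw-w)\,\omega(Tw-w).
\]
By \eqref{eq:equimeasurable}, the last integral is at most
\[
(\Lambda-1)\int_{\R^{n-1}}\|w(\cdot,x')\|_1\,
\omega\bigl(\|(Tw-w)(\cdot,x')\|_\infty\bigr)\,\mathrm dx'.
\]
This is $o(\Lambda-1)$ by Proposition~\ref{prop:inflation} and dominated
convergence. On the other hand, \eqref{eq:equimeasurable} and \eqref{eq:polya}
give
\[
J_\sigma(Tw)\leqslant\Lambda m-\Lambda\int
\bigl(A(\nabla w)-A(\Lambda^{-1}\partial_1w,\nabla'w)\bigr).
\]
Consequently,
\[
\int\frac{A(\nabla w)-A(\Lambda^{-1}\partial_1w,\nabla'w)}{\Lambda-1}
\leqslant m+o(1)\qquad\text{as }\Lambda\downarrow1.
\]
The integrand is nonnegative. Almost everywhere on $\{v=u\}$ we have $w=u$ and
$\nabla w=\nabla u\in\mathcal O$, and there the integrand tends to
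$X_1\partial_1u$. By Fatou's lemma,
$\int_{\{v=u\}}X_1\partial_1u\leqslant m\leqslant J_\sigma(v)$. Let
$\sigma\downarrow0$.
\end{proof}

\section{Proof of the Liouville theorem}\label{sec:liouville}

In this section $u$ is an entire solution and $f>0$ on $(0,\infty)$. Fix
$s_0\in(0,1]$ with $\overline{B_{2s_0}}\subset\mathcal O$. Constants may depend
on $A$, $f$, the exponents, and $\|u\|_\infty$ when this is finite.

\subsection{The infimum and a height bound}

\begin{lemma}\label{lem:inf}
One has $\essinf u=0$. If {\rm(ii)} holds, then $u$ is bounded. If $u$ is
bounded, then $\int_{B_R}H\leqslant CR^n$ for $R\geqslant1$.
\end{lemma}

\begin{proof}
Suppose that $m\coloneqq\essinf u>0$. For small $\rho>0$ and
$0\leqslant t\leqslant1$, set $\psi_t\coloneqq(m+t-\rho|x|)_+$ and
$Y(t)\coloneqq\int(\psi_t-u)_+$. Then $Y'(t)=|\{u<\psi_t\}|$ for a.e.\ $t$. Since
$f$ has a positive minimum on $[m,m+1]$, \eqref{eq:cut1} gives
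$Y\leqslant C\rho Y'$. Hence
\[
e^{c/\rho}\,Y(1/2)\leqslant Y(1)\leqslant C\rho^{-n}.
\]
As $\rho\downarrow0$, $Y(1/2)$ increases to $\int(m+\frac12-u)_+>0$, a
contradiction.

Under (ii), $u$ is Lipschitz, with constant $L$ say. If $u(x_0)=t>0$, then
$t/2\leqslant u\leqslant3t/2$ on $B_{t/(2L)}(x_0)$. Apply \eqref{eq:cut1} to the
function which equals $2t$ on this ball and decreases radially to zero with
slope $s_0$. We get $t^{n+1}\min_{[t/2,3t/2]}f\leqslant Ct^n$, which bounds $t$.

Finally, let $u$ be bounded. Let $\psi$ equal $\|u\|_\infty+1$ on $B_R$ and
decrease radially to zero with slope $s_0$. Testing with $(\psi-u)_+$ and using
\eqref{eq:convexity}, we obtain
\[
\int_{\{u<\psi\}}H\leqslant\int_{\{u<\psi\}}X\cdot\nabla\psi
\leqslant\frac12\int_{\{u<\psi\}}\bigl(H+A(2\nabla\psi)\bigr).
\]
The last assertion follows.
\end{proof}

\subsection{A hole-filling inequality}

Assume now \eqref{eq:pohozaev-condition} and \eqref{eq:subcritical}, and write
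\[
\mathcal E(\Omega)\coloneqq\int_\Omega\bigl(H+F(u)\bigr)\,\mathrm dx.
\]

\begin{lemma}\label{lem:hole}
For every compactly supported $\psi\in\mathcal V$,
\[
\mathcal E(\{u\leqslant\psi\})\leqslant C\mathcal R,\qquad
\mathcal R\coloneqq\int_{\{0<\psi<u\}}\bigl(H+F(u)+A(\nabla\psi)\bigr).
\]
\end{lemma}

\begin{proof}
Let $v\coloneqq u\wedge\psi$ and $G\coloneqq\{u\leqslant\psi\}$. Test
\eqref{eq:main} with $v$. By \eqref{eq:convexity} and $uf(u)\leqslant qF(u)$,
\begin{equation}\label{eq:nehari}
\int_G\bigl(H-uf(u)\bigr)=\int_{\{0<\psi<u\}}\bigl(\psi f(u)-X\cdot\nabla\psi\bigr)
\leqslant q\mathcal R.
\end{equation}
By \eqref{eq:subcritical} there is $\varepsilon>0$ such that the numbers
$\alpha_i\coloneqq(1/p_i-1/q)_++\varepsilon$ have sum $1$. Since
$X_i\partial_iu\geqslant0$ for each $i$, \eqref{eq:pohozaev-condition} gives
\[
\sum_i\alpha_iX_i\partial_iu\geqslant A(\nabla u)-\frac Hq+\varepsilon H.
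\]
Theorem~\ref{thm:energy} applies by Lemma~\ref{lem:inf}. Multiplying
\eqref{eq:energy} by $\alpha_i$ and summing, we find
\begin{equation}\label{eq:summed}
0\leqslant\int_G\sum_i\alpha_iX_i\partial_iu\leqslant J(v)
\leqslant\int_G\bigl(A(\nabla u)-F(u)\bigr)+\mathcal R.
\end{equation}
The last two displays and \eqref{eq:nehari} yield
\[
\varepsilon\int_GH\leqslant\int_G\Bigl(\frac Hq-F(u)\Bigr)+\mathcal R
\leqslant\frac1q\int_G\bigl(H-uf(u)\bigr)+\mathcal R\leqslant2\mathcal R.
\]
Also $\int_GF(u)\leqslant\int_GH+\mathcal R$ by \eqref{eq:summed}.
\end{proof}

\subsection{Iteration and completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $M\coloneqq\esssup u\in(0,\infty]$. By Lemma~\ref{lem:inf}, either
$M<\infty$, in which case we put $\gamma\coloneqq0$, or $M=\infty$ and (i) holds
with some $\gamma>1$. Define
\[
h_i(t)\coloneqq s_0t^{q/p_i}\quad(0<t\leqslant1),\qquad
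h_i(t)\coloneqq s_0t^\gamma\quad(t\geqslant1).
\]
By \eqref{eq:pohozaev-condition}, $A(se_i)/s^{p_i}$ is nondecreasing on
$(0,s_0]$ and $F(t)/t^q$ is nonincreasing. It follows that
$A(h_i(t)e_i)\leqslant C\min\{F(t),t^q\}$ for all $t>0$. Considering separately
$t\geqslant\tau$ and $t<\tau$, and using $F(2t)\leqslant2^qF(t)$, we get
\begin{equation}\label{eq:profile}
A\bigl(h_i(t+\tau)e_i\bigr)\leqslant C\bigl(F(t)+\tau^q\bigr),
\qquad t\geqslant0,\ \tau>0.
\end{equation}

Let $\psi_i$ solve $\psi_i'=h_i(\psi_i+\tau)$, $\psi_i(0)=0$. It reaches $M$ at
the finite time
\[
\lambda_i(\tau)\coloneqq\int_0^M\frac{\mathrm dt}{h_i(t+\tau)}.
\]
Extend $\psi_i$ by $0$ to the left and by $M$ to the right. For a box
$Q=\prod_i(-r_i,r_i)$, let $Q'$ be the box with half-sides
$r_i+\lambda_i(\tau)$, and for $k>0$ set
\[
\psi(x)\coloneqq k\wedge\min_i\psi_i\bigl(r_i+\lambda_i(\tau)-|x_i|\bigr).
\]
This Lipschitz function equals $k\wedge M$ on $Q$ and vanishes outside $Q'$.
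Almost everywhere, $\nabla\psi$ is zero or one of the vectors
$\pm h_i(\psi+\tau)e_i$. By \eqref{eq:profile}, $\psi\in\mathcal V$ and
$A(\nabla\psi)\leqslant C(F(u)+\tau^q)$ on $\{\psi<u\}$. Apply
Lemma~\ref{lem:hole} and let $k\to\infty$. Since
$\mathcal E(Q\cap\{u>k\})\to0$, we obtain
$\mathcal E(Q)\leqslant C\mathcal E(Q'\setminus Q)+C\tau^q|Q'|$. Thus
\begin{equation}\label{eq:filled}
\mathcal E(Q)\leqslant\theta\,\mathcal E(Q')+\tau^q|Q'|,
\end{equation}
with $\theta\in(0,1)$ independent of $Q$ and $\tau>0$.

Put $b\coloneqq1$ if $M<\infty$. Otherwise choose $b>1$ with $\theta b^q<1$. Fix
$r>0$ and $0<\tau<1/2$. Start with $Q^0\coloneqq(-r,r)^n$, and let
$Q^{j+1}\coloneqq(Q^j)'$ be formed with the parameter $b^j\tau$. Write
\[
L_i\coloneqq\tau^{-(q/p_i-1)_+}|\log\tau|^2.
\]
If $M<\infty$, then $\lambda_i(\tau)\leqslant CL_i$, and $\mathcal E(Q^j)$ grows
at most polynomially in $j$ by Lemma~\ref{lem:inf}. If $M=\infty$, then
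\[
\sum_{j\geqslant0}\lambda_i(b^j\tau)
\leqslant C\int_\tau^\infty\frac{1+\log(t/\tau)}{h_i(t)}\,\mathrm dt\leqslant CL_i,
\]
so the boxes $Q^j$ stay in a bounded set. In both cases
$\theta^j\mathcal E(Q^j)\to0$, and $Q^j$ has half-sides at most $r+CjL_i$.
Iterating \eqref{eq:filled} gives
\[
\mathcal E(Q^0)\leqslant\tau^q\sum_{j\geqslant0}(\theta b^q)^j|Q^{j+1}|
\leqslant C(r)\,\tau^{\,q\left(1-\sum_i(1/p_i-1/q)_+\right)}|\log\tau|^{2n}.
\]
By \eqref{eq:subcritical}, the right side tends to zero as $\tau\downarrow0$.
Since $r$ is arbitrary, $F(u)=0$ a.e. This contradicts $M>0$.
\end{proof}

\section{The critical exponent}\label{sec:critical}

Let $u\not\equiv0$ be as in Theorem~\ref{thm:critical}, and put
$a\coloneqq(n-2)/2$. Constants in this section may depend on $u$. The matrix
$D^2A(0)$ is diagonal. After multiplying the equation by a constant and
dilating each coordinate, we may assume that $D^2A(0)=I$ and
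$f(t)/t^{2^*-1}\to1$. Then $uf(u)$ and $F(u)$ are comparable with $u^{2^*}$.

\subsection{Standard estimates and the defect}

We have $X=\mathbf a\nabla u$, where
$\mathbf a\coloneqq\int_0^1D^2A(t\nabla u)\,\mathrm dt$ is uniformly elliptic.
A rescaling $U(x)=\kappa u(y+\rho x)$ solves
\begin{equation}\label{eq:rescaled}
-\diver(\mathbf a\nabla U)=VU,\qquad V\coloneqq\rho^2f(u)/u,
\end{equation}
with $\mathbf a$ and $u$ evaluated at $y+\rho x$. Here $V$ is comparable with
$\rho^2u^{2/a}$. As a quasilinear equation, \eqref{eq:rescaled} has ellipticity
constants independent of $\kappa,\rho,y$. We use two standard facts.
\begin{enumerate}
\item[(S1)] If $V$ is bounded on a ball, then
$\|U\|_{C^{1,\alpha}(B)}\leqslant C\inf_BU$ on smaller concentric balls $B$, with
$C$ depending on the radii and on the bound for $V$. See
\cite[Theorem~8.20]{GT} and \cite{Tolksdorf}.
\item[(S2)] On every ball,
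$\int_{B_r}(U+r|\nabla U|+r^2VU)\leqslant Cr^n\inf_{B_{2r}}U$. This follows from
the weak Harnack inequality \cite[Theorem~8.18]{GT}, after testing with
$\zeta^2U^{-\varepsilon}$ and with $\zeta$, where $\zeta$ is a cutoff.
\end{enumerate}
In particular $u>0$ and $|\nabla u|\leqslant Cu$. Hence $\mathbf a$ is close to
$I$ wherever $u$ is small.

Define the defect
\[
\mathcal D\coloneqq\frac n2\bigl(H-2A(\nabla u)\bigr)+a\bigl(2^*F(u)-uf(u)\bigr)
\geqslant0.
\]
The Pohozaev identity, which applies because $u\in W^{2,2}_{\mathrm{loc}}\cap C^1$,
reads in the rescaled variables
\begin{equation}\label{eq:pohozaev}
\begin{split}
\kappa^2\rho^{2-n}\int_{B_{\rho r}(y)}\mathcal D
=\int_{\partial B_r}\Bigl[&(x\cdot\nabla U+aU)\,\mathbf a\nabla U\\
&-\kappa^2\rho^2\bigl(A(\nabla u)-F(u)\bigr)x\Bigr]\cdot\nu.
\end{split}
\end{equation}

\begin{lemma}\label{lem:defect}
There is $c>0$ such that, for all $y\in\R^n$, $R>0$, and integers
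$1\leqslant k\leqslant cR$,
\[
\int_{B_R(y)}\mathcal D\leqslant\frac Ck\int_\Gamma u^{2^*}
+\frac{Ck}{R^2}\int_\Gamma u^2,\qquad
\Gamma\coloneqq B_{3R}(y)\setminus B_{R/2}(y).
\]
\end{lemma}

\begin{proof}
Take $y=0$, and divide $B_{2R}\setminus B_R$ into $k$ shells
$\Sigma=B_{r+R/k}\setminus B_r$. For one of them let $\zeta$ equal $1$ on $B_r$
and decrease linearly to $0$ across $\Sigma$. If $c$ is small, the gradient of
$v\coloneqq\zeta u$ stays in a fixed compact subset of $\mathcal O$, so
$A(\nabla v)\leqslant C|\nabla v|^2$. Summing \eqref{eq:energy} over $i$, and
testing \eqref{eq:main} with $v$, we see that both
\[
\int_{B_r}\bigl(H-nA(\nabla u)+nF(u)\bigr)\qquad\text{and}\qquad
\int_{B_r}\bigl(H-uf(u)\bigr)
\]
are at most $C\int_\Sigma(|\nabla u|^2+u^{2^*}+k^2R^{-2}u^2)$. The first plus $a$
times the second is $\int_{B_r}\mathcal D\geqslant\int_{B_R}\mathcal D$. Now
average over the shells and use Caccioppoli's inequality
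$\int_{B_{2R}\setminus B_R}|\nabla u|^2\leqslant C\int_\Gamma(u^{2^*}+R^{-2}u^2)$.
\end{proof}

\subsection{A Harnack inequality at small amplitude}

For the Laplacian the next estimate is due to Schoen; see \cite{LiZhang}.

\begin{lemma}\label{lem:harnack}
There are $\delta,C>0$ such that, if $u\leqslant\delta$ on $B_{2r}(x)$, then
\[
\sup_{B_r(x)}u\cdot\inf_{B_{2r}(x)}u\leqslant Cr^{2-n},\qquad
\int_{B_r(x)}u^{2^*}\leqslant C.
\]
\end{lemma}

\begin{proof}
The second bound follows from the first, since
$\int_{B_r}f(u)\leqslant Cr^{n-2}\inf_{B_{2r}}u$ by (S2). If the first fails,
there are balls with $u\leqslant1/j$ on $B_{2r_j}(x_j)$ and
\[
r_j^{n-2}\sup_{B_{r_j}(x_j)}u\cdot\inf_{B_{2r_j}(x_j)}u\longrightarrow\infty.
\]
We pass to subsequences without comment.

\smallskip\noindent
\emph{The bubble.}
Let $y_j$ maximize $(2r_j-|y-x_j|)^{n-2}u(y)$ on $B_{2r_j}(x_j)$, and set
\[
M_j\coloneqq u(y_j),\quad\ell_j\coloneqq M_j^{-1/a},\quad
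R_j\coloneqq\frac{2r_j-|y_j-x_j|}{2\ell_j},\quad
v_j\coloneqq\frac{u(y_j+\ell_j\,\cdot)}{M_j}.
\]
Then $v_j(0)=1$, $v_j\leqslant2^{n-2}$ on $B_{R_j}$, and
\begin{equation}\label{eq:large-inf}
R_j^{n-2}\inf_{B_{R_j}}v_j\longrightarrow\infty.
\end{equation}
In particular $R_j\to\infty$. On $B_{R_j}$, the coefficients of the equation for
$v_j$ tend uniformly to $I$, and its right side is $(1+o(1))v_j^{2^*-1}$. By
(S1), $v_j\to\mathcal B$ in $C^1_{\mathrm{loc}}$, where $\mathcal B>0$ and
$-\Delta\mathcal B=\mathcal B^{2^*-1}$. By \cite[Corollary~8.2]{CGS},
$\mathcal B$ is a standard bubble. Let $m\coloneqq\int\mathcal B^{2^*-1}$, let
$\Phi$ be the fundamental solution of $-\Delta$, and fix $\Theta>m$ with
$\mathcal B\leqslant\Theta\Phi/2$.

\smallskip\noindent
\emph{The first contact.}
Let $\rho_j\leqslant R_j$ be the largest radius such that
$v_j\leqslant\Theta\Phi$ in $B_{\rho_j}$. Then $\rho_j\to\infty$, and
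$\rho_j/R_j\to0$ by \eqref{eq:large-inf}. The functions
$U_j\coloneqq\rho_j^{n-2}v_j(\rho_j\,\cdot)$ satisfy $U_j\leqslant\Theta\Phi$ in
$B_1$, with equality at points $z_j\to z\in\partial B_1$. Let $V_j$ be the
corresponding potentials in \eqref{eq:rescaled}.

By (S2), $U_j$ is bounded in $W^{1,1}_{\mathrm{loc}}(\R^n)$. Thus
$U_j\to U\geqslant0$ in $L^1_{\mathrm{loc}}$, and $-\Delta U$ is the vague limit
of the measures $\sigma_j\coloneqq V_jU_j\,\mathrm dx$. Since
$v_j^{2^*-1}\leqslant C(1+|x|)^{-n-2}$ on $B_{\rho_j}$, this limit is $m\delta_0$
in $B_1$. Hence $U=m\Phi+h$, where $h$ is superharmonic in $\R^n$ and harmonic
in $B_1$. As $h\geqslant-m\Phi$, the minimum principle gives $h\geqslant0$.

We claim that $h\not\equiv0$. If $V_j$ is bounded on $B_{1/4}(z)$, then $U_j\to U$
uniformly near $z$ by (S1), so $h(z)=(\Theta-m)\Phi(z)>0$. Otherwise, maximize
$(\frac12-|x-z|)^aU_j(x)$ on $B_{1/2}(z)$. In the original variables this gives
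a point where $u$ takes a value $t_j\leqslant2^{n-2}M_j$. Around it
$u\leqslant2^at_j$ on a ball which lies in the image of $B_{1/2}(z)$ and whose
radius, divided by $t_j^{-1/a}$, tends to infinity. By (S1),
$u\geqslant ct_j$ on the concentric ball $B$ of radius $t_j^{-1/a}$. Therefore
\[
\sigma_j(B_{1/2}(z))\geqslant M_j\int_Bf(u)\geqslant\frac{cM_j}{t_j}\geqslant c'>0,
\]
and $\Delta h\neq0$. This proves the claim, and hence $h(0)>0$.

\smallskip\noindent
\emph{The sign of the flux.}
In $B_1\setminus\{0\}$ we have $V_j\leqslant C\rho_j^{-2}|x|^{-4}$, so
$U_j\to U$ there in $C^1_{\mathrm{loc}}$. The term containing $F$ in
\eqref{eq:pohozaev} is $O(V_jU_j^2)$. Passing to the limit, we obtain
\[
\int_{\partial B_r}\Bigl[(x\cdot\nabla U+aU)\nabla U-\frac12|\nabla U|^2x\Bigr]
\cdot\nu\geqslant0,\qquad0<r<1.
\]
For $U=m\Phi+h$ the integral tends to $-am\,h(0)<0$ as $r\downarrow0$. This is a
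contradiction.
\end{proof}

\subsection{Counting cores and completion of the proof}

Decrease $\delta$ so that $K\coloneqq\{u\geqslant\delta\}$ is nonempty. There is
$c_0>0$ with
\begin{equation}\label{eq:core-cost}
\int_{B_1(z)}\mathcal D\geqslant c_0\qquad\text{for all }z\in K.
\end{equation}
Otherwise, by (S1), translates of $u$ would converge in $C^1_{\mathrm{loc}}$ to a
positive solution whose defect vanishes on $B_1$. This is impossible if
$tf<2^*F$. If $2A<\xi\cdot DA$, the limit would be constant on $B_1$, contrary to
$f>0$.

Let $Z$ be a maximal subset of $K$ with mutual distances at least $2$, and set
\[
N(R)\coloneqq\sup_x\#\bigl(Z\cap B_R(x)\bigr).
\]
For $R\geqslant1$ we have $1\leqslant N(R)\leqslant CR^n$ and, by covering,
$N(2R)\leqslant CN(R)$.

\begin{lemma}\label{lem:count}
For $R\geqslant2$, one has $N(R)\leqslant C(\log R)^n$.
\end{lemma}

\begin{proof}
Split a ball $B_R(x)$ according to the size of $d\coloneqq\dist(\cdot,K)$. The
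part where $d<1$ has volume at most $CN(R)$. For $1\leqslant2^j\leqslant R$, the
part where $2^j\leqslant d<2^{j+1}$ lies within $2^{j+2}$ of $Z\cap B_{5R}(x)$.
It is thus covered by $CN(R)$ balls of radius $2^{j-1}$ centered in it. The part
where $d\geqslant R$ is covered by $C$ balls of radius $R/2$ centered in it.
Lemma~\ref{lem:harnack} applies to all these balls, so
\[
\int_{B_R(x)}u^{2^*}\leqslant CN(R)\log R.
\]
By H\"older's inequality,
$R^{-2}\int_{B_R(x)}u^2\leqslant C(N(R)\log R)^{1-2/n}$. For large $R$ we may use
Lemma~\ref{lem:defect} on $B_{2R}(x)$ with $k$ comparable to $N(R)^{1/n}$. With
\eqref{eq:core-cost}, this gives
\[
c_0\,\#\bigl(Z\cap B_R(x)\bigr)\leqslant\int_{B_{2R}(x)}\mathcal D
\leqslant CN(R)^{1-1/n}\log R.
\]
Take the supremum over $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
For each $j\geqslant2$ there are $z_j\in Z$ and $r_j\geqslant j$ such that $Z$
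misses the annulus $\{r_j/j\leqslant|x-z_j|\leqslant jr_j\}$. Indeed, if this
failed for some $j$, then $N_*(s)\coloneqq\inf_{z\in Z}\#(Z\cap B_s(z))$ would
satisfy $N_*(4j^2s)\geqslant2N_*(s)$ for $s\geqslant1$. It would then grow at
least like a positive power of $s$, contrary to Lemma~\ref{lem:count}.

Set $U_j\coloneqq r_j^au(z_j+r_j\,\cdot)$. The image of any compact subset of
$\R^n\setminus\{0\}$ eventually misses $K$. By Lemma~\ref{lem:harnack}, $U_j$ is
bounded in $L^{2^*}_{\mathrm{loc}}(\R^n\setminus\{0\})$.

Suppose first that $U_j$ is not locally bounded in $\R^n\setminus\{0\}$. By
Lemma~\ref{lem:harnack}, along a subsequence its infimum over some fixed ball
tends to zero. By (S2), $U_j\to0$ in $L^1_{\mathrm{loc}}$, and hence in
$L^2(B_3\setminus B_{1/2})$. For each fixed $k$, \eqref{eq:core-cost} and
Lemma~\ref{lem:defect} on $B_{r_j}(z_j)$ give $c_0\leqslant C/k+o(1)$. This is
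false for large $k$.

Therefore a subsequence converges in $C^1_{\mathrm{loc}}(\R^n\setminus\{0\})$ to
a solution $U\geqslant0$ of $-\Delta U=U^{2^*-1}$. By \eqref{eq:pohozaev} and
\eqref{eq:core-cost},
\[
c_0\leqslant\int_{\partial B_1}\Bigl[(x\cdot\nabla U+aU)\nabla U
-\Bigl(\frac12|\nabla U|^2-\frac{U^{2^*}}{2^*}\Bigr)x\Bigr]\cdot\nu.
\]
By \cite[Theorem~8.1]{CGS}, either $U$ extends to a smooth entire solution, or
$U$ is radial about the origin. In the first case the integral vanishes. In the
second, $y(t)\coloneqq e^{at}U(e^t)$ solves $y''-a^2y+y^{2^*-1}=0$ on $\R$, and
the integral equals
\[
|\mathbb S^{n-1}|\Bigl(\frac12(y')^2-\frac{a^2}2y^2+\frac{y^{2^*}}{2^*}\Bigr).
\]
An orbit on which this conserved quantity is positive crosses $y=0$
transversally, which is impossible. This completes the proof.
\end{proof}

\section{Universal bounds and sharpness in the orthotropic case}\label{sec:ortho}

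Equation \eqref{eq:ortho} corresponds to $A(\xi)=\sum_i|\xi_i|^{p_i}/p_i$ and
$f(t)=t^{q-1}$. Equality holds in \eqref{eq:pohozaev-condition}, and (i) holds
when $q>\max_ip_i$. Thus the nonexistence statements of
Corollary~\ref{cor:ortho} follow from Theorem~\ref{thm:main}. It remains to
prove the interior bound and the existence statement. Write
$Q_R\coloneqq(-R,R)^n$.

\begin{lemma}\label{lem:degiorgi}
Let $r\geqslant\max_ip_i$ and $\sum_i(1/p_i-1/r)<1$. There is
$\eta=\eta(n,\vec p,r)>0$ with the following property. If $u\geqslant0$,
$\partial_iu\in L^{p_i}_{\mathrm{loc}}(Q_1)$,
$0\leqslant-\Delta_{\vec p}\,u\leqslant1+u^{r-1}$ in $Q_1$, and
$\int_{Q_1}u^r\leqslant\eta$, then $u\leqslant1$ in $Q_{1/2}$.
\end{lemma}

\begin{proof}
This is De Giorgi's iteration. Put $1/\bar p\coloneqq\frac1n\sum_i1/p_i$. For
compactly supported $z$, Troisi's inequality \cite{Troisi} and H\"older's
inequality give
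\[
\|z\|_r\leqslant C\,|\{z\neq0\}|^{\frac1r+\frac1n-\frac1{\bar p}}
\prod_i\|\partial_iz\|_{p_i}^{1/n}.
\]
(If $\bar p\geqslant n$, apply Troisi's inequality with smaller exponents.) Let
$k_j\coloneqq1-2^{-j}$, $s_j\coloneqq(1+2^{-j})/2$, and
$Y_j\coloneqq\int_{Q_{s_j}}(u-k_j)_+^r$. Let $\zeta$ be a cutoff between
$Q_{s_{j+1}}$ and $Q_{s_j}$, and test with $z\coloneqq\zeta^r(u-k_{j+1})_+$.
Since $1+u\leqslant C2^j(u-k_j)$ on $\{u>k_{j+1}\}$, we obtain, for some $b>1$,
\[
|\{z\neq0\}|+\sum_i\int|\partial_iz|^{p_i}\leqslant Cb^jY_j.
\]
Hence $Y_{j+1}\leqslant C(b^jY_j)^{1+r/n}$, and $Y_j\to0$ if $Y_0$ is small.
\end{proof}

We also use the following compactness property. If $u_j$ are uniformly bounded
solutions of \eqref{eq:ortho}, with exponents $q_j\to q$, on sets exhausting
$\R^n$, then a subsequence converges in $L^1_{\mathrm{loc}}$ to an entire
solution $u$. Indeed, Caccioppoli's inequality bounds $\partial_iu_j$ in
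$L^{p_i}_{\mathrm{loc}}$. Testing with a cutoff times $u_j-u$ and using strict
monotonicity shows that the gradients converge locally in measure.

\begin{proof}[Proof of the interior bound]
We use the rescaling argument of Pol\'a\v cik, Quittner, and Souplet \cite{PQS}.
Let $b_i\coloneqq q/p_i-1>0$. The equation is invariant under
\[
u\longmapsto u^{y,\lambda}(x)\coloneqq
\lambda^{-1}u\bigl(y_1+\lambda^{-b_1}x_1,\dots,y_n+\lambda^{-b_n}x_n\bigr).
\]
Since $\sum_ib_i<q$, we have $\int_{Q_1}(u^{y,\lambda})^q\to0$ as
$\lambda\to\infty$. By Lemma~\ref{lem:degiorgi} with $r=q$, solutions are locally
bounded. Let $u^*(x)\coloneqq\lim_{s\downarrow0}\esssup_{B_s(x)}u$, which is upper
semicontinuous and satisfies $u\leqslant u^*$ a.e. By scaling with
$\lambda=1/d(y)$, it suffices to bound $u^*(0)$ for solutions in $Q_1$.

Suppose that $u_j^*(0)\to\infty$. Put $\beta\coloneqq\min_ib_i$, let $y_j$
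maximize $(\frac12-|y|)^{1/\beta}u_j^*(y)$ on $\overline{B_{1/2}}$, and set
$\lambda_j\coloneqq u_j^*(y_j)/2$. The solutions
$v_j\coloneqq u_j^{y_j,\lambda_j}$ are bounded by $2^{1+1/\beta}$ on balls of
radius $\frac12(\frac12-|y_j|)\lambda_j^\beta\to\infty$. Since $v_j^*(0)=2$,
Lemma~\ref{lem:degiorgi} gives $\int_{Q_1}v_j^q>\eta$. Their limit is a
nontrivial bounded entire solution, contrary to Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of existence]
Suppose that $\sum_i(1/p_i-1/q)_+\geqslant1$, and choose $q_*\leqslant q$ with
$\sum_i(1/p_i-1/q_*)_+=1$. At least two indices satisfy $p_i<q_*$. A solution
in the corresponding variables extends to $\R^n$ as a function independent of
the others. So we may assume that
\[
\alpha_i\coloneqq\frac1{p_i}-\frac1{q_*}>0\quad\text{for all }i,\qquad
\sum_i\alpha_i=1.
\]
Let $\eta$ be given by Lemma~\ref{lem:degiorgi} for $r\coloneqq\max_ip_i<q_*$.

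Assume first that $q>q_*$, and fix $R>1$. Let $\mathcal C$ be the set of
functions $v:Q_R\to[0,1]$ which are even in each variable and nonincreasing in
each $|x_i|$. It is convex and compact in $L^1$. For $v\in\mathcal C$ and
$s\geqslant0$, let $U(v,s)$ be the unique variational solution of
\[
-\Delta_{\vec p}\,U=\min\{s,1\}\,v^{q-1}\ \text{ in }Q_R,\qquad
U=(s-1)_+\ \text{ on }\partial Q_R.
\]
It depends continuously on $(v,s)$ in $L^r$, by uniqueness and compact
embedding. By the comparison principle it is nonnegative and nondecreasing in
$s$. Comparison with its reflections in the hyperplanes $x_i=\mathrm{const}$
shows that it is even in each variable and nonincreasing in each $|x_i|$.

The integral $\int_{Q_1}U(v,s)^r$ goes from $0$ to $\infty$, and equals $\eta$ for
exactly one $s=s(v)>0$. Indeed, two such values $s<s'$ would give the same
function on $Q_1$. This forces $s'\leqslant1$ and $v=0$ on $Q_1$, whence $v=0$ and
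$U=0$, a contradiction. Being unique and bounded, $s(v)$ is continuous. By
Lemma~\ref{lem:degiorgi} and monotonicity, $U(v,s(v))\in\mathcal C$. Schauder's
theorem provides $u\in\mathcal C$ with $u=U(u,s)$, $s=s(u)$.

Suppose that $s\leqslant1$. Then $u$ has zero boundary values. Extend it by zero,
and set $u_\lambda(x)\coloneqq u(\lambda^{\alpha_1}x_1,\dots,\lambda^{\alpha_n}x_n)$
for $\lambda>1$. Testing with $u_\lambda-u$ and using convexity, we get
\[
\mathcal A(u_\lambda)-\mathcal A(u)\geqslant s\int u^{q-1}(u_\lambda-u).
\]
Divide by $\lambda-1$ and let $\lambda\downarrow1$. This gives
\[
-\frac1{q_*}\sum_i\int|\partial_iu|^{p_i}\geqslant-\frac sq\int u^q.
\]
Since $\sum_i\int|\partial_iu|^{p_i}=s\int u^q>0$, this contradicts $q>q_*$.

Hence $s>1$, and $u$ solves \eqref{eq:ortho} in $Q_R$, with $0\leqslant u\leqslant1$
and $\int_{Q_1}u^r=\eta$. Letting $R\to\infty$ gives an entire solution with the
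same two properties. Since $\eta$ does not depend on $q$, letting
$q\downarrow q_*$ gives one for $q=q_*$ as well; in that case existence also
follows from \cite{ElHamidiRakotoson}. The proof of Corollary~\ref{cor:ortho} is
complete.
\end{proof}

\end{document}
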